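\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

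\title{Abelian varieties that split modulo infinitely many primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an abelian variety over a number field whose Shimura variety is compact. We prove that $A$ is geometrically non-simple modulo infinitely many primes as soon as this Shimura variety contains a divisor along which the endomorphism algebra is not a field. In particular, every abelian fourfold of Mumford type acquires an elliptic factor modulo infinitely many primes. The proof is an arithmetic intersection argument on orthogonal and unitary Shimura varieties over totally real fields. It uses Hecke correspondences, the Hodge--Tate map and a gap principle, and it needs no Borcherds products.
\end{abstract}

\maketitle

\section{Introduction}

Consider an abelian variety $A$ over a number field $k\subset\CC$. We say that $A$ \emph{splits} at a prime $\fp$ of good reduction if the geometric reduction $A_{\bar\fp}$ is not simple. Florit \cite{florit} proved that $A$ splits at all but finitely many primes when its endomorphism algebra is noncommutative. When $\End^0(A_\CC)$ is a field, the split primes should have density zero after a finite extension of $k$, and they do under the Mumford--Tate conjecture \cite{zywina}. The question is then whether there are infinitely many of them. We show that there are, provided that $A$ lies in a compact Shimura variety on which Florit's obstruction, or an actual splitting, appears in codimension one.

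Let $G_A$ be the simply connected cover of the derived Mumford--Tate group of $A$, and let $X_A$ be the $G_A(\RR)$-orbit of the Hodge structure of $A$. For a small congruence subgroup $\Gamma\subset G_A(\QQ)$, the connected Shimura variety $S_A=\Gamma\backslash X_A$ carries an abelian scheme $\cA$ having $A$ as a fibre. We call it the \emph{Hodge family} of $A$. The variety $S_A$ is compact exactly when $G_A$ is anisotropic over $\QQ$.

\begin{theorem}\label{theorem:main}
Suppose that $S_A$ is compact, and that it contains an irreducible divisor $Z$ such that $\End^0(\cA_s)$ is not a field for any $s\in Z(\CC)$. Then $A$ splits at infinitely many primes of $k$.
\end{theorem}

If the $3$-torsion of $A$ is rational over $k$, these reductions are already non-simple over the residue field, for $\fp\nmid 3$ \cite{silverberg}. The theorem applies in particular to varieties with no endomorphisms. Recall that a fourfold $A$ is \emph{of Mumford type} if $\End(A_\CC)=\ZZ$ and its Mumford--Tate group is not $\mathrm{GSp}_8$ \cite{mumford}.

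\begin{corollary}\label{corollary:examples}
Let $A$ be an abelian variety over a number field with $\End(A_\CC)=\ZZ$.
\begin{enumerate}
\item If $A$ is a fourfold of Mumford type, then $A_{\bar\fp}$ contains an elliptic curve for infinitely many $\fp$.
\item Suppose $G_A=\Res_{F/\QQ}\Spin(W)$, where $F\neq\QQ$ is totally real and $W$ is a quadratic space of odd dimension at least $5$ that is indefinite at exactly one real place. Then $A$ splits at infinitely many primes.
\item If $A$ and $A'$ are fourfolds of Mumford type over $k$ in the same Hodge family, then $A_{\bar\fp}$ and $A'_{\bar\fp}$ are isogenous for infinitely many $\fp$.
\end{enumerate}
\end{corollary}

The model for these statements is the theorem of Charles \cite{charles} that two elliptic curves are isogenous modulo infinitely many primes. Shankar and Tang \cite{st} proved that abelian surfaces with real multiplication split infinitely often. Shankar, Shankar, Tang and Tayou \cite{sstt,tayou} treated the Shimura varieties of quadratic spaces over $\QQ$, and with them all abelian surfaces. The last three papers rely on Borcherds products. Theorem~\ref{theorem:main} needs quadratic spaces $(W,Q)$ over a totally real field $F$, whose Shimura varieties have no cusps. One can apply \cite{sstt} to the trace form of $Q$, but the special vectors $e$ found in this way come with no control on the class of $Q(e)$ in $F^\times/F^{\times2}$. When $\dim W$ is odd, as in parts (1) and (2) of the corollary, it is this class that decides whether $e$ splits the variety. For Mumford's fourfolds the possible reductions were studied by Noot \cite{noot}. For points of Shimura curves satisfying further hypotheses, infinitely many supersingular primes are found in \cite{supersingular}.

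Our main technical result is Theorem~\ref{theorem:intersection}: modulo infinitely many primes, the Hecke orbit of a point meets the Hecke orbit of any \emph{prescribed} special divisor. The plan of comparing the height of a Hecke orbit with local intersection numbers is due to Charles, and the use of lattices of special endomorphisms comes from \cite{st,sstt}. Heights in isogeny classes were studied through $p$-adic Hodge theory by Kisin and Mocz \cite{km}. What we add is that no asymptotic formula is needed on either side of the comparison. An elementary $\ell$-adic count (Lemma~\ref{lemma:count}) replaces equidistribution at every place, and a gap principle along a geometric sequence of scales handles the points that are extremely close to the divisor.

The general problem remains open. We say nothing about families without such a divisor, for instance about a generic abelian threefold. Heuristics like those of \cite{ah} suggest that split primes are much rarer there. We also give no lower bound for the number of split primes, and for non-compact $S_A$ we add nothing to the papers above.

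Section~\ref{section:hecke} is devoted to Theorem~\ref{theorem:intersection}. In Section~\ref{section:proof} we identify the divisors along which endomorphism algebras grow, and we deduce Theorem~\ref{theorem:main} and Corollary~\ref{corollary:examples}.

\subsection*{Notation}
We write $\End^0=\End\otimes\QQ$. We view $\Qbar$ inside $\CC$ and put $\CC_\infty=\CC$. The letters $c$ and $C$ denote positive constants, which may change from line to line. They do not depend on the index $n$ of a Hecke correspondence, or on the choice of a point in a Hecke orbit.

\section{Hecke orbits and special divisors}\label{section:hecke}

Let $F$ be a totally real field with a real place $\tau_0$. We treat two cases together.
\begin{enumerate}
\item[(O)] $E=F$, and $(W,Q)$ is a quadratic space over $F$ of dimension $r\geq3$ and signature $(r-2,2)$ at $\tau_0$. We put $G=\Res_{F/\QQ}\Spin(W)$.
\item[(U)] $E/F$ is a CM extension, and $W$ is a Hermitian space over $E$ of dimension $r\geq3$ and signature $(r-1,1)$ at $\tau_0$. We put $Q(e)=\langle e,e\rangle$ and $G=\Res_{F/\QQ}\SU(W)$.
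\end{enumerate}
In both cases we assume that $Q$ is positive definite at the other real places, and that $G$ is anisotropic. The Hermitian symmetric domain $X$ of $G$ consists of oriented negative planes in $W\otimes_{F,\tau_0}\RR$, which in case (U) are complex lines. We fix $e_0\in W$ with $Q(e_0)$ totally positive. The planes orthogonal to $e_0$ form a hypersurface $X(e_0)\subset X$.

The form $q=\Tr_{F/\QQ}Q$ has exactly two negative squares. Choose an $\cO_E$-lattice $L\subset W$ on which $q$ is integral, and let $H$ be the Clifford algebra of $(L,q)$. The group $G$ acts on $H_\QQ$ by left multiplication, through $\Spin(W,q)$. Let $U=\prod U_p\subset G(\mathbb A_f)$ be a neat compact open subgroup that stabilizes $L$ and $H$ and acts trivially on $H/12H$. By strong approximation,
\[
S=G(\QQ)\backslash X\times G(\mathbb A_f)/U
\]
is a quotient of $X$. It is a smooth projective variety. The Kuga--Satake construction gives a polarized abelian scheme $\cK\to S$ with homology $H$, whose moduli map is finite.

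Left multiplication embeds $W$ in $\End(H_\QQ)$, with $W\cap\End(H)=L$. For each prime $\ell$ we get a local subsystem $W_\ell\subset\End(V_\ell\cK)$ with an action of $E$, and $L_\ell=W_\ell\cap\End(T_\ell\cK)$ is stable under $\cO_E$. An endomorphism of a geometric fibre $\cK_y$ is \emph{special} if it lies in $W_\ell$. If $y$ is the image of $\xi\in X$, the special endomorphisms are the vectors of $L$ orthogonal to $\xi$. They form an $\cO_E$-module of rank less than $r$. We measure endomorphisms by the Rosati norm $\|e\|^2=\Tr(ee^\dagger)$.

We use two standard facts.
\begin{enumerate}[(S1)]
\item There is a number field $k$ over which $S$, $\cK$ and all Hecke correspondences coming from $G(\mathbb A_f)$ are defined \cite{deligne79}. Since Hodge classes on abelian varieties are absolutely Hodge \cite{deligne82}, we may assume the same for all the $W_\ell$ with their $E$-actions.
\item Since $G$ is anisotropic, $S$ has a proper normal model at each finite place of $k$ over which $\cK$ extends to a polarized abelian scheme \cite{lee,madapusi}. By normality, $W_\ell$ and its $E$-action extend to this model when $\ell$ is invertible on it.
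\end{enumerate}
For the rest of the section we fix a point $x\in S(k)$, the image of $\xi_0\in X$, such that $\cK_x$ has no nonzero special endomorphism.

\subsection{Counting Hecke translates}

Call an odd prime $\ell$ \emph{admissible} if it splits completely in $E$ and $G$ is split over $\QQ_\ell$. There are infinitely many such primes; fix one. Then $W\otimes\QQ_\ell=\bigoplus_{\fl}W_\fl$, where $\fl$ runs over the primes of $E$ above $\ell$, and each $W_\fl$ is an absolutely irreducible representation of dimension $r$. Choose a cocharacter $\nu$ of $G_{\QQ_\ell}$ whose nonzero weights on each $W_\fl$ are $2$ and $-2$, both with multiplicity one. It is nontrivial in every simple factor of $G_{\QQ_\ell}$.

Put $g_n=\nu(\ell)^n$, and let $T_n$ be the Hecke correspondence of $Ug_nU$. For $y=[\xi,1]\in S$, the points of $T_ny$ are
\[
z=[\xi,ug_n],\qquad u\in U_\ell.
\]
We write $\PP$ and $\EE$ for probability and average with respect to the Haar measure on $U_\ell$. For each such $z$ there is an $\ell$-power quasi-isogeny $\cK_z\to\cK_y$ that respects the polarizations, $W_\ell$ and the action of $E$. It identifies $T_\ell\cK_z$ with $ug_nT_\ell\cK_y$. In particular, no point of $T_nx$ has a nonzero special endomorphism.

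For a finite-dimensional space $\mathcal F$ of regular functions on $G_{\QQ_\ell}$, there are $C,\alpha>0$ such that
\begin{equation}\label{eq:sublevel}
\PP\big(|f(u)|\leq t\sup\nolimits_{U_\ell}|f|\big)\leq Ct^\alpha
\qquad(0\neq f\in\mathcal F,\ t>0).
\end{equation}
Indeed, covering $U_\ell$ by translates of the big cell reduces this to polynomials of bounded degree, for which see \cite[\S2]{kt}.

\begin{lemma}\label{lemma:count}
Let $\Lambda\subset L\otimes\ZZ_\ell$ be a finitely generated $\cO_E$-module of rank at most $r$, with $\Lambda[1/\ell]\cap(L\otimes\ZZ_\ell)=\Lambda$. Let $\|\cdot\|$ be a Euclidean norm on $\Lambda_\RR$ that is at least $a>0$ on $\Lambda\setminus\{0\}$. Let $\Pi\subset\Lambda_\QQ$ be an $E$-subspace of dimension less than $r$. Then, for $b>0$,
\[
\PP\big(ug_n(L\otimes\ZZ_\ell)\text{ contains some }e\in\Pi\cap\Lambda[1/\ell]\text{ with }0<\|e\|\leq b\big)\leq C\ell^{-\delta n}.
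\]
Here $\delta>0$ is independent of $\Lambda,\Pi,a,b$, and $C$ depends on them only through $b/a$.
\end{lemma}

\begin{proof}
We use the $\ell$-adic norms $|\cdot|$ defined by $L$. Let $w_\fl\in W_\fl$ be a vector of weight $-2$, and let $\phi_\fl$ be the coordinate along the line of weight $2$. If $e\in ug_n(L\otimes\ZZ_\ell)$, then for all $\fl$
\begin{equation}\label{eq:position}
|e_\fl\wedge uw_\fl|\leq C,\qquad |\phi_\fl(u^{-1}e_\fl)|\leq C\ell^{-n}.
\end{equation}
Since $W_\fl$ is irreducible and $U_\ell$ is Zariski dense, we have $\sup_u|\psi(uw)|\geq c|\psi||w|$ for every vector $w$ and linear form $\psi$. We apply \eqref{eq:sublevel} to these functions of $u$ and of $u^{-1}$. Put $R=\dim_\QQ W$ and $\eta=\alpha/2R$.

Suppose first that $|e_\fl|\geq\ell^{\eta n}$ for some $\fl$. As $\dim_E\Pi<r$, we can fix a linear form $\psi_\fl$ of norm one on $W_\fl$ that vanishes on the image of $\Pi$. Contracting the first inequality of \eqref{eq:position} with $\psi_\fl$ gives $|\psi_\fl(uw_\fl)|\leq C\ell^{-\eta n}$. This event does not depend on $e$, and it has probability at most $C\ell^{-\alpha\eta n}$.

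Otherwise $\ell^{\lceil\eta n\rceil}e\in\Lambda$, which leaves at most $C\ell^{R\eta n}$ candidates for $e$. Each of them has $|e|\geq a/b$, because $|e|\cdot e$ is a nonzero element of $\Lambda$. So for each candidate the second inequality of \eqref{eq:position} has probability at most $C\ell^{-\alpha n}$. The total is at most $C\ell^{-\alpha n/2}$.
\end{proof}

\subsection{An ample divisor and its height}

\begin{lemma}\label{lemma:ample}
There is an effective ample divisor $D$ on $S$ whose components are images of hypersurfaces $\gamma X(e_0)$ with $\gamma\in G(\QQ)$.
\end{lemma}

\begin{proof}
Let $Z_0\subset S$ be the image of $X(e_0)$. View the harmonic form representing $[Z_0]$ as a vector-valued function on $G(\QQ)\backslash G(\mathbb A)$. By strong approximation, the only $G(\QQ_\ell)$-invariant $L^2$ functions on this space are the constants. The Howe--Moore theorem \cite{hm} therefore shows that the classes $[T_nZ_0]/\deg T_n$ converge in $H^2(S,\RR)$ to the class of an invariant form, namely the $G(\RR)$-average of the current of integration on $Z_0$.

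This form is semipositive and nonzero, so it is K\"ahler if $X$ is irreducible. The remaining case is (O) with $r=4$. There $X$ is a product of two discs and $X(e_0)$ is the graph of an isomorphism between them, so the form is positive on both factors. The K\"ahler cone is open, and we take $D=T_nZ_0$ for some large $n$.
\end{proof}

We now fix $D$ and enlarge $k$ so that $D$ is defined over it. In what follows, $\ell$ is any admissible prime, not necessarily the one used to construct $D$. We also fix $b>0$ such that every point of $D$ has a nonzero special endomorphism of norm at most $b/2$.

Let $h_D$ be a Weil height for $D$, and let $h_F(z)$ be the stable Faltings height of $\cK_z$. By (S2), $h_F$ is a Weil height for the determinant of the Hodge bundle, which is ample on $S$. Hence $ch_D-C\leq h_F\leq Ch_D+C$. For $z\in T_nx$, the variety $\cK_z$ is linked to $\cK_x$ by an isogeny of degree at most $\ell^{Cn}$. Thus for $n\geq1$
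\begin{equation}\label{eq:size}
h_D(z)\leq Cn,\qquad [k(z):k]\leq\deg T_n\leq\ell^{Cn}.
\end{equation}

\begin{proposition}\label{proposition:height}
The average of $h_D$ over $T_nx$ is at least $cn-C$.
\end{proposition}

\begin{proof}
It is enough to treat $h_F$. Let $g=\dim\cK_x$. The quasi-isogeny $\cK_z\to\cK_x$ identifies the spaces of invariant $g$-forms. It preserves their integral structures away from $\ell$. It also preserves their archimedean norms, because it has degree one. Only the places above $\ell$ contribute to $h_F(z)-h_F(x)$.

Fix $\iota\colon\Qbar\to\CC_\ell$. For an abelian scheme over $\cO_{\CC_\ell}$ with Tate module $T$, the Hodge--Tate map $T^\vee(1)\otimes\cO_{\CC_\ell}\to\omega$ is functorial, and its cokernel is killed by $\ell$ \cite{fargues}. After a choice of generators, its $g$-th exterior power for $\cK_x$ is a nonzero vector $\beta\in\bigwedge^gV_\ell\cK_x\otimes\CC_\ell$, which spans the determinant of the Hodge--Tate subspace. Comparing the lattices $T$ and $ug_nT$, we see that the contribution of $\iota$ is
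\[
\log|g_n^{-1}u^{-1}\beta|+O(1).
\]

We claim that $G$ does not fix $\beta$. The Hodge--Tate cocharacter lies in the connected $\ell$-adic monodromy group \cite{serre}, and hence in $\GSpin(W,q)$ by \cite{deligne82}. If its weights on $W$ are $\pm a_i$, its weights on the Clifford algebra are, up to a common shift, the numbers $\frac12\sum\pm a_i$. There are exactly two of these, so exactly one $a_i$ is nonzero. The Hodge--Tate subspace is therefore the kernel of multiplication by an isotropic vector of $W\otimes\CC_\ell$, and it determines the line through this vector. Since $G$ stabilizes no line in $W\otimes\CC_\ell$, the claim follows.

As $\nu$ is nontrivial in every simple factor, it has a positive weight on the representation generated by $\beta$. Therefore $|g_n^{-1}u^{-1}\beta|\geq c\ell^n|f(u)|$ for a nonzero regular function $f$ on $G_{\QQ_\ell}$. By \eqref{eq:sublevel}, $\log|f|$ is integrable on $U_\ell$. So the average contribution of $\iota$ is at least $n\log\ell-C$. The cycle $T_nx$ is defined over $k$, so we conclude by averaging over the finitely many embeddings $k\to\CC_\ell$.
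\end{proof}

\subsection{Local intersections}

Fix a place $p\neq\ell$ of $\QQ$, possibly $p=\infty$, and an embedding $\iota\colon\Qbar\to\CC_p$. Let $\lambda$ be a local Weil function for $D$ on $S(\CC_p)$. Our aim is to bound the average of $\lambda$ over $T_nx$. We begin with the points at a moderate distance from $D$.

\begin{lemma}\label{lemma:moderate}
For every $\varepsilon>0$ there is a $t$ such that, for all large $n$, we have $\PP(\lambda(z)\geq t)\leq\varepsilon$ on $T_nx$.
\end{lemma}

\begin{proof}
Let $\varepsilon'>0$. Apply Lemma~\ref{lemma:count} to the lattice $\Lambda$ of special endomorphisms at an arbitrary point $y$, with $\Pi=\Lambda_\QQ$ and $a=1$. We obtain a $j$ such that, for every $y$, at most a proportion $\varepsilon'$ of $T_jy$ lies on $D$. On a finite cover of $S$, the correspondence $T_j$ is given by morphisms $\pi_1,\dots,\pi_N$ to $S$. Any family of more than $\varepsilon'N$ of the divisors $\pi_i^*D$ has empty intersection, so the minimum of their Weil functions is bounded. Hence there is a $t$ such that, for every $y$, at most a proportion $\varepsilon'$ of $T_jy$ has $\lambda\geq t$.

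Choose an open subgroup $U'=U'_+U'_0U'_-$ of $U_\ell$ with an Iwahori factorization relative to $\nu$. For $u'=u_+u_0u_-\in U'$ and $n\geq j$,
\[
g_{n-j}u'g_j=(g_{n-j}u_+u_0g_{n-j}^{-1})\,g_n\,(g_j^{-1}u_-g_j)\in U'g_nU'.
\]
So if $u\in U_\ell$ and $u'\in U'$ are uniform and independent, then $[\xi_0,ug_{n-j}u'g_j]$ is uniform in $T_nx$. For fixed $u$ it lies in $T_jy$, with $y=[\xi_0,ug_{n-j}]$. This gives $\PP(\lambda\geq t)\leq[U_\ell:U']\,\varepsilon'$, and $U'$ does not depend on $\varepsilon'$.
\end{proof}

To points closer to $D$ we attach approximate special endomorphisms. For $z\in S(\Qbar)$ we define a ring $\mathcal R(z)\subset\End(T_\ell\cK_z)$, a Euclidean norm $\|\cdot\|$ on it, and an additive obstruction map $\theta$.
\begin{itemize}
\item If $p=\infty$, then $\mathcal R(z)=\End H_1(\iota\cK_z(\CC),\ZZ)$. The norm is the Hilbert--Schmidt norm for the metric of the polarization, which extends the Rosati norm. We let $\theta(e)$ be the antilinear part of $e$.
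\item If $p<\infty$, then $\mathcal R(z)$ is the endomorphism ring of $\iota\cK_z$ over $\cO_{\CC_p}/p^2$, with the Rosati norm. It embeds in the endomorphism ring of the special fibre. It acts on $H^1_{\mathrm{dR}}(\iota\cK_z/\cO_{\CC_p})$ through crystalline cohomology, and $\theta(e)$ is the induced map $H^0(\Omega^1)\to H^1(\cO)$. By Grothendieck--Messing theory \cite{messing}, for $m\geq2$ the element $e$ lifts modulo $p^m$ if and only if $|\theta(e)|\leq p^{-m}$.
\end{itemize}
In both cases $\theta(e)=0$ exactly when $e$ is an endomorphism of $\cK_z$. Put
\[
\Lambda(z)=\{e\in W_\ell:\ \cO_E\,e\subset\mathcal R(z)\},\qquad\Lambda=\Lambda(x).
\]
The ring $\mathcal R(x)\otimes\ZZ_\ell$ is a saturated subring of $\End(T_\ell\cK_x)$, so $\Lambda$ satisfies the hypotheses of Lemma~\ref{lemma:count}. By our assumption on $x$, the map $\theta$ is injective on $\Lambda$. For $z\in T_nx$, the quasi-isogeny $\cK_z\to\cK_x$ preserves $\|\cdot\|$ and $|\theta|$, since $p\neq\ell$. It gives inclusions
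\begin{equation}\label{eq:lattices}
\Lambda(z)\subset\Lambda[1/\ell]\cap ug_n(L\otimes\ZZ_\ell)\subset\ell^{-Cn}\Lambda.
\end{equation}
Fix a $\ZZ$-basis $(\omega_i)$ of $\cO_E$ that contains $1$.

\begin{lemma}\label{lemma:vectors}
Let $n\geq1$ and $z\in T_nx$.
\begin{enumerate}
\item If $\lambda(z)\geq C$, there is an $e\in\Lambda(z)$ with $0<\|e\|\leq b$ and $|\theta(\omega_ie)|\leq\exp(-c\lambda(z))$ for all $i$.
\item There is a constant $C_1$ such that every $e\in\Lambda(z)$ with $0<\|e\|\leq b$ satisfies $|\theta(e)|\geq\exp(-\ell^{C_1n})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the \L ojasiewicz inequality \cite{jks}, there is a $y\in D(\Qbar)$ at distance at most $\exp(-c\lambda(z))$ from $z$ in $S(\CC_p)$. Take a special endomorphism $e$ of $\cK_y$ with $0<\|e\|\leq b/2$. All the $\omega_ie$ are also endomorphisms of $\cK_y$. If $p=\infty$, we move them to $z$ by parallel transport. If $p<\infty$, then $y$ and $z$ are congruent modulo $p^m$ on the model of (S2), with $m\geq c\lambda(z)$, and we move them by the resulting isomorphism between $\cK_y$ and $\cK_z$ modulo $p^m$. Both operations respect $W_\ell$ and the action of $E$, and both give the stated bounds.

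(2) Let $\mathcal H\to S$ be the scheme of nonzero special endomorphisms of norm at most $2b$. Being special is an open and closed condition on the endomorphism scheme, so $\mathcal H$ is finite over $S$. Let $f_1,\dots,f_N$ be homogeneous equations for its image. We claim that
\begin{equation}\label{eq:loj}
\max_i|f_i(z)|\leq C|\theta(e)|^c,
\end{equation}
where the coordinates of $z$ are normalized to have maximum absolute value one.

If $p=\infty$, cover $S(\CC)$ by finitely many small balls. On each ball, $e$ is one of finitely many flat sections, and the zeros of the real analytic function $|\theta(e)|^2$ lie in the image of $\mathcal H$. So \eqref{eq:loj} is the analytic \L ojasiewicz inequality. If $p<\infty$, the same definition extends $\mathcal H$ to a finite scheme over the model of (S2), and for some fixed $M$ all the $p^Mf_i^M$ vanish on it. When $|\theta(e)|\leq p^{-m}$ with $m\geq2$, the pair $(z,e)$ gives a point of this scheme modulo $p^m$. This proves \eqref{eq:loj}.

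Since $z$ has no nonzero special endomorphism, some $f_i(z)$ is nonzero. Liouville's inequality and \eqref{eq:size} give $|f_i(z)|\geq\exp(-\ell^{Cn})$, and (2) follows.
\end{proof}

The next two lemmas say that few points are very close to $D$, and that at most scales no point is extremely close. The exponent $\delta$ is that of Lemma~\ref{lemma:count}, and $R=\dim_\QQ W$.

\begin{lemma}\label{lemma:deep}
There is a $C_2$ such that $\PP(\lambda(z)\geq C_2n)\leq C\ell^{-\delta n}$ on $T_nx$.
\end{lemma}

\begin{proof}
Let $\Pi\subset\Lambda_\QQ$ be the $E$-span of the vectors that Lemma~\ref{lemma:vectors}(1) attaches to the points with $\lambda(z)\geq C_2n$. By Lemma~\ref{lemma:count}, it suffices to show that $\dim_E\Pi<r$ for large $n$.

Otherwise $\Pi=\Lambda_\QQ$, and this space has a $\QQ$-basis $(v_j)$ made of vectors of the form $\omega_ie$. These have bounded norm and, by \eqref{eq:lattices}, denominators at most $\ell^{Cn}$. Fix a nonzero $v\in\Lambda$, independently of $n$. Cramer's rule gives a relation $Nv=\sum N_jv_j$, with integer coefficients of size at most $\ell^{Cn}$ and $N\neq0$. Hence $|\theta(v)|\leq\ell^{Cn}\exp(-cC_2n)$. If $C_2$ is large enough, this contradicts $\theta(v)\neq0$ for large $n$.
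\end{proof}

Call $n$ \emph{exceptional} for $\iota$ if $\lambda(z)>\ell^{\delta n/2}$ for some $z\in T_nx$.

\begin{lemma}\label{lemma:gap}
Let $M>2C_1/\delta$ be an integer with $M\geq2$, and let $I\geq1$. If $n_0$ is large, then at most $R$ of the integers $n_i=M^in_0$, $0\leq i\leq I$, are exceptional for $\iota$.
\end{lemma}

\begin{proof}
For each exceptional $n_i$, Lemma~\ref{lemma:vectors} gives a nonzero $v_i\in\ell^{-Cn_I}\Lambda$ with $\|v_i\|\leq b$ and
\[
\exp(-\ell^{C_1n_i})\leq|\theta(v_i)|\leq\exp(-c\,\ell^{\delta n_i/2}).
\]
The $\ZZ$-rank of $\Lambda$ is at most $R$. So any $R+1$ of these vectors satisfy a nontrivial linear relation with integer coefficients of size at most $\ell^{Cn_I}$. Let $i$ be the least index that occurs in it. Solving for $v_i$ gives
\[
\exp(-\ell^{C_1n_i})\leq|\theta(v_i)|\leq\ell^{Cn_I}\exp(-c\,\ell^{\delta Mn_i/2}).
\]
This is false for large $n_0$, since $n_I\leq M^In_i$ and $\delta M/2>C_1$.
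\end{proof}

We can now compare the global and local estimates.

\begin{theorem}\label{theorem:intersection}
Let $\mathcal S$ be a projective model of $S$ over $\cO_k[1/N]$. For infinitely many primes $p$ there are points $y,z\in S(\Qbar)$ such that:
\begin{enumerate}
\item $z$ lies in the image of $G(\QQ)\xi_0$, and $y$ lies in the image of $G(\QQ)X(e_0)$;
\item $y$ and $z$ have the same reduction on $\mathcal S$ at some place of $\Qbar$ above $p$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose not. Choose a finite set $\Sigma$ of places of $\QQ$ containing $\infty$, the divisors of $N$, and all primes with the stated property. Enlarge it so that, outside $\Sigma$, the divisor $D$ extends to a flat Cartier divisor $\mathcal D$ on $\mathcal S$. Only now do we choose an admissible prime $\ell\notin\Sigma$.

By strong approximation, each $z\in T_nx$ lies in the image of $G(\QQ)\xi_0$. It does not meet $\mathcal D$ outside $\Sigma$, not even above $\ell$, because by flatness a point of intersection would lift to some $y\in D(\Qbar)$. So the local heights defined by $\mathcal D$ vanish outside $\Sigma$. As $T_nx$ is defined over $k$, we get
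\[
\EE\,h_D=\frac1{[k:\QQ]}\sum_{p\in\Sigma}\ \sum_{\iota\colon k\to\CC_p}\EE\,\lambda_\iota+O(1),
\]
where the averages are over $T_nx$, and each $\iota$ is extended to $\Qbar$ in any way.

Apply Lemma~\ref{lemma:gap} to all these $\iota$, with a common $M$ and with $I=R\,[k:\QQ]\,\#\Sigma$. We find arbitrarily large $n$ that are not exceptional for any of them. Let $\varepsilon>0$. For large such $n$, Lemmas~\ref{lemma:moderate} and~\ref{lemma:deep} give
\[
\EE\,\lambda_\iota\leq t+\varepsilon C_2n+C\ell^{-\delta n}\ell^{\delta n/2},
\]
where only $t$ depends on $\varepsilon$. Thus $\liminf_n\frac1n\EE\,h_D\leq0$, which contradicts Proposition~\ref{proposition:height}.
\end{proof}

\section{Proof of the main theorem}\label{section:proof}

We return to $A$, and put $V=H_1(A(\CC),\QQ)$. Let $Z\subset S_A$ be an irreducible divisor, and let $X_Z$ be an irreducible component of its preimage in $X_A$. Let $B\subset\End(V)$ be the algebra of endomorphisms common to all the Hodge structures in $X_Z$. It is the endomorphism algebra of the very general fibre over $Z$, and it contains $\End^0(A_\CC)$.

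If this inclusion is strict, then $X_Z$ is a component of a Hodge locus, and so it is totally geodesic. Totally geodesic complex hypersurfaces in Hermitian symmetric domains are classified (Onishchik; see \cite{bo,koma}). Let $\fg=\operatorname{Lie}G_A$. There are decompositions $X_A=X_0\times X_1$ and $X_Z=Y_0\times X_1$ such that the ideal $\fg_0\subset\fg_\RR$ acting on $X_0$ and the stabilizer $\fh_0$ of $Y_0$ form one of the pairs
\begin{equation}\label{eq:pairs}
\big(\mathfrak{so}(m,2),\mathfrak{so}(m-1,2)\big),\ m\geq1,\qquad
\big(\mathfrak{su}(m,1),\mathfrak u(m-1,1)\big),\ m\geq2.
\end{equation}
The first series includes a point in a disc ($m=1$) and the diagonal in a product of two discs ($m=2$). We need the corresponding rational forms. They are surely known to experts, and we include the argument.

\begin{proposition}\label{proposition:forms}
Suppose that $S_A$ is compact and $B\neq\End^0(A_\CC)$. Then $G_A=G\times G'$ and $X_A=X\times X'$, where $(G,X)$ is of type \textup{(O)} or \textup{(U)}, and $X_Z=X(e_0)\times X'$ for some $e_0$ with $Q(e_0)=1$.
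\end{proposition}

\begin{proof}
Let $\fh\subset\fg$ be the image of the Lie algebra of the centralizer of $B$ in the Mumford--Tate group. It is defined over $\QQ$. The algebra $\fh_\RR$ stabilizes $X_Z$, and it contains the transvections along $X_Z$ and the complex structure at each point of $X_Z$. Hence its projection to $\fg_0$ is $\fh_0$, and it contains every noncompact simple ideal of $\fg_\RR$ outside $\fg_0$.

Recall that the simple ideals of $\fg_\CC$ are all defined over a totally real field. Those contained in $\fh_\CC$ form a Galois-stable set, and none of them lies in $\fg_0$. So a Galois conjugate of a simple ideal of $\fg_0$ either lies in $\fg_0$ or is compact. When $\fg_0$ has two factors, a conjugate of $\fg_0$ cannot have one compact and one noncompact factor, since the projection of $\fh_\RR$ would be the graph of a real isomorphism between them. Thus every conjugate of $\fg_0$ other than itself is compact. For the same reason, after applying a Galois automorphism, distinct conjugates have no common factor. It follows that $\fg_0$ is defined over a totally real field $F$, and that its conjugates add up to a $\QQ$-factor of $\fg$ with symmetric domain $X_0$.

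In the first case of \eqref{eq:pairs}, the standard representation is the only irreducible representation of $\fg_{0,\CC}$ of dimension $m+2$ with a nonzero $\fh$-invariant vector. Its isomorphism class is therefore defined over $F$. The invariants form a line. Normalizing the descent isomorphisms on a generator $e_0$ of this line shows that the representation descends to an $F$-space $W$ containing $e_0$. It carries an invariant quadratic form, which we scale so that $Q(e_0)=1$. This form has signature $(m,2)$ at one real place and is positive definite at the others.

In the second case, the two irreducible representations of dimension $m+1$ are exchanged by every complex conjugation. Their classes are therefore defined over a CM extension $E/F$. Each contains a unique $\fh$-stable line, so we get in the same way an $E$-space $W$, a vector $e_0$, and an invariant Hermitian form with $\langle e_0,e_0\rangle=1$. In both cases $Y_0=X(e_0)$, and the decomposition of $\fg$ gives one of the simply connected group $G_A$.
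\end{proof}

\begin{theorem}\label{theorem:embedding}
Suppose that $S_A$ is compact. For infinitely many primes $\fp$ of $k$, the reduction map on $\End^0(A_\CC)$ extends to an embedding $B\hookrightarrow\End^0(A_{\bar\fp})$ that preserves characteristic polynomials.
\end{theorem}

\begin{proof}
We may assume $B\neq\End^0(A_\CC)$, and we are free to enlarge $k$ and to shrink $\Gamma$. By Proposition~\ref{proposition:forms} we can take $S_A=S\times S'$, with $S$ as in Section~\ref{section:hecke}. Then $A$ is the fibre at an algebraic point $(x,x')$. The point $x$ has no nonzero special endomorphism $e$, for otherwise the Hodge structure of $A$ would factor through the stabilizer of the line $Ee$, a proper subgroup of its Mumford--Tate group.

Restrict $\cA$ to $S\times\{x'\}$, and spread it out to an abelian scheme over a projective model $\mathcal S$ over some $\cO_k[1/N]$. Let $p,y,z$ be as in Theorem~\ref{theorem:intersection}. Elements of $G(\QQ)$ give isogenies from $\cA_z$ to $A$, and from $\cA_y$ to the fibre at a point of $X_Z$. So $B$ acts on $\cA_y$ up to isogeny. It therefore acts on the common reduction of $\cA_y$ and $\cA_z$, which is isogenous to $A_{\bar\fp}$ for a prime $\fp$ above $p$. Finally, $\End^0(A_\CC)$ acts on the whole family and commutes with $G$, so these identifications respect its action.
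\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
By hypothesis, the semisimple algebra $B$ is not a field. By Theorem~\ref{theorem:embedding}, it embeds in $\Delta=\End^0(A_{\bar\fp})$ for infinitely many $\fp$. If $B$ has a nontrivial idempotent, we are done.

Otherwise $B$ is a noncommutative division algebra, and we use the obstruction of \cite{florit}. Discard the finitely many residue characteristics $p$ above which $B$ ramifies, and suppose that $A_{\bar\fp}$ is simple. As $\dim A\geq2$, Tate's theorem \cite{tate} shows that the division algebra $\Delta$ ramifies only above $p$. Let $K\subset\Delta$ be the field generated by the centres of $B$ and $\Delta$. The centralizer $\Delta'$ of $K$ is a division algebra with centre $K$, ramified only above $p$. It equals $BK\otimes_K\Delta''$, where $\Delta''$ is the centralizer of $B$. Since $BK$ is split above $p$, the index of $\Delta'$ divides that of $\Delta''$. This is absurd, because $\Delta''$ has smaller dimension.
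\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:examples}]
In all three parts $G_A$ is almost simple over $\QQ$ and has a compact real factor, so $S_A$ is compact.

(1) By \cite{mz,mumford}, $G_A$ is the norm-one group of a quaternion algebra $\mathbf D$ over a totally real cubic field $F$, split at exactly one real place. The space $V\otimes\Qbar$ is the tensor product of the three standard representations, and $S_A$ is a curve. For each prime $p$, at most one quadratic extension of $\QQ_p$ embeds in a completion of $F$. By weak approximation there is then a $d\in\QQ_{>0}$ such that $F(\sqrt{-d})$ splits $\mathbf D$, and hence embeds in $\mathbf D$.

View $\sqrt{-d}$ as an element of $\operatorname{Lie}G_A$. It acts on $V$ with characteristic polynomial $(T^2+9d)(T^2+d)^3$. It is an endomorphism of the Hodge structure at its fixed point in $X_A$, and we take the image of this point as $Z$. By Theorem~\ref{theorem:embedding}, infinitely many $A_{\bar\fp}$ have a quasi-endomorphism with this characteristic polynomial. The factor $T^2+9d$ cuts out an elliptic curve.

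(2) Write $\dim W=2m+1$ and $f=[F:\QQ]$, and scale $Q$ so that it has the signatures of case (O). As $V$ is absolutely irreducible, the classification of symplectic embeddings \cite[\S\S1.3, 2.3]{deligne79} shows that $V\otimes\Qbar$ is the tensor product of the spin representations at the $f$ embeddings $\tau$ of $F$. The determinant of $Q$ is totally positive. By the Hasse--Minkowski theorem it equals $Q(e_0)$ for some $e_0$, and then $e_0^\perp$ has square determinant. So a suitable multiple $\zeta$ of the product of an orthogonal basis of $e_0^\perp$ satisfies $\zeta^2=(-1)^m$ in the even Clifford algebra, and it commutes with $\Spin(e_0^\perp)$.

Let $\zeta_\tau$ denote its action on the factor at $\tau$. The sum $\sum_\tau\zeta_\tau$ is Galois invariant, so it lies in $\End(V)$. It is an endomorphism of every Hodge structure in $X(e_0)$. Its square has the eigenvalues $(-1)^mf^2$ and $(-1)^m(f-2)^2$, which are rational and distinct because $f\geq2$. Hence no fibre over $X(e_0)$ is simple, and Theorem~\ref{theorem:main} applies.

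(3) Let $G^{\mathrm{ad}}$ be the common adjoint Mumford--Tate group of $A$ and $A'$. By Goursat's lemma, that of $A\times A'$ is either $G^{\mathrm{ad}}\times G^{\mathrm{ad}}$ or the graph of an automorphism. Such an automorphism preserves the split real place, so it is $F$-linear, and hence it is conjugation by an element of $\mathbf D^\times$. This element acts on $V$ by Mumford's norm map \cite{mumford}, and it gives an isogeny between $A_\CC$ and $A'_\CC$.

In the other case, the domain of $A\times A'$ is $X_A\times X_A$. The diagonal is a divisor, along which $B=\mathrm M_2(\QQ)$. By Theorem~\ref{theorem:embedding}, for infinitely many $\fp$ the two projectors of $A_{\bar\fp}\times A'_{\bar\fp}$ extend to a system of matrix units. So $A_{\bar\fp}$ and $A'_{\bar\fp}$ are isogenous.
\end{proof}

\end{document}
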